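\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Assumption}[Thm]{Assumption}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\calo}{\mathcal O}
\newcommand{\cala}{\mathcal A}
\newcommand{\calg}{\mathcal G}
\newcommand{\calh}{\mathcal H}
\newcommand{\call}{\mathcal L}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vp}{\varpi}
\newcommand{\ga}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\bfun}{\mathbf 1}
\newcommand{\ov}{\overline}
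\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\As}{\mathrm{As}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[A class number formula for adjoint motives]{Mirabolic orbital integrals and a class number formula for adjoint motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under some local and residual hypotheses, we prove an exact class number formula for the adjoint motive of an ordinary automorphic representation of a definite unitary group of any rank, over every layer of the cyclotomic $\zz_p$-extension. Consequently the algebraic and analytic $\mu$- and $\lambda$-invariants agree, and the congruence periods are compatible with base change up to $p$-adic units. The proof twists by a character the mirabolic orbital integrals of Xiao and of Leslie--Xiao--Zhang. Its main new ingredient is a trace formula expressing a Grothendieck residue on a Hecke algebra through Gross's refined regulators.
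\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wiles \cite{Wiles} showed that the order of the adjoint Selmer group of a modular form is its congruence number, and hence a normalized adjoint $L$-value. Iwasawa theory predicts that such a formula persists along the cyclotomic tower, with a single period serving for all the layers. For $\GL(2)$, divisibilities in this direction come from Eisenstein congruences \cite{Urban} and Euler systems \cite{LZ}, and Tilouine--Urban \cite{TU} proved the integral period relation for quadratic base change. In higher rank, Ricoul \cite{Ric1,Ric2} obtained divisibilities for quadratic base change of $\GL(3)$ and $\mathrm U(3)$, and Asai residues are interpolated in ordinary families in \cite{Tw}. As far as we know, no exact formula along the tower is in the literature for $n\geq 3$.

In this paper we prove one for unitary groups of any rank. Our starting point is an identity of Xiao \cite{Xiao}, which Leslie--Xiao--Zhang \cite{LXZ} extend and use in their work on unitary Friedberg--Jacquet periods. It writes a stable orbital integral for a unitary group as a \emph{mirabolic} orbital integral for $\GL_n$, taken against the quadratic character $\eta$. The mirabolic side still makes sense when $\eta$ is replaced by $\eta\chi$. We let $\chi$ vary through characters of $p$-power order and study the result modulo $p$.

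\subsection{The main conjecture}
Let $E/F$ be a CM extension of a totally real field, with quadratic character $\eta$. Let $n\geq2$, let $p>2n+1$ be a prime, and fix an isomorphism $\ov\qq_p\simeq\cc$. Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_E)$, regular algebraic of weight $\xi=(\xi_{\tau,1}\geq\dots\geq\xi_{\tau,n})_{\tau:F\to\ov\qq_p}$. Let $\rho:G_E\to\GL_n(\calo)$ be its Galois representation. Here $\calo$ is a large enough $p$-adic ring of integers, with uniformizer $\vp$ and residue field $k$, and $\val$ is the valuation of $\ov\qq_p$ with $\val(\vp)=1$. We write $\omega$ for the mod $p$ cyclotomic character and $S_p$ for the set of places of $F$ above $p$.

\begin{Assumption}\label{Ass}
\begin{enumerate}
\item $E/F$ is unramified at all finite places. It splits at $S_p$ and at the places whose residue cardinality is even or less than $n$. The prime $p$ is unramified in $F$.
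\item There is a finite set $S$ of at least two split places, disjoint from $S_p$, such that $\Pi$ is unramified outside $S$ and supercuspidal above $S$. For $v\in S$, the order of $\GL_n$ over the residue field of $v$ is prime to $p$.
\item $\Pi$ is ordinary at $p$, and at each place above $p$ the diagonal characters of $\ov\rho$ satisfy $\ov\chi_i/\ov\chi_j\neq1,\omega$ for $i\neq j$.
\item $\SL_n(k_0)\subset\ov\rho(G_E)\subset k^\times\GL_n(k_0)$ for a subfield $k_0\subset k$.
\end{enumerate}
\end{Assumption}
The first two conditions allow a simple trace formula, like the hypotheses of the global theorems stated in \cite{LXZ}. The last two are of Taylor--Wiles type.

The action of $G_E$ on $\End(\rho)$ extends to the adjoint representation $\Ad$ of $G_F$, and $L(s,\Pi,\Ad)=L(s,\Pi,\As^{(-1)^n})$. All $L$-functions are without archimedean factors unless stated otherwise. At $v\in S_p$ the ordinary flag gives a Borel subalgebra $\fb\subset\Ad$, whose Cartan quotient $\ft$ has trivial local Galois action.

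Let $F_\infty=\bigcup F_m$ be the cyclotomic $\zz_p$-extension, $\Gamma=\Gal(F_\infty/F)$, and let $\Pi_m$ be the base change of $\Pi$ to $EF_m$. The Selmer group
\[
\Sel(F_m)\subset H^1(F_m,\Ad\otimes\qq_p/\zz_p)
\]
consists of the classes that are unramified outside $p$ and that, above $p$, come from a class for $\fb$ whose image for $\ft$ is unramified. We will see that it is finite. Set $\fc=\vp^{\len\Sel(F)}$, and let $X_\infty$ be the Pontryagin dual of $\varinjlim\Sel(F_m)$.

For $v\in S_p$, let $\beta_{v,1},\dots,\beta_{v,n}$ be the inducing characters of $\Pi_v$, in the ordinary order (\S\ref{ss:forms}). For $\Sigma=S_p$ and a character $\chi$ of $p$-power order, put
\begin{equation}\label{eqn:L}
\call_\Sigma(\chi)=\frac{L^\Sigma(s,\Pi,\Ad\otimes\chi)}{\prod_{v\in\Sigma}\ga_v(s,\chi)}\bigg|_{s=0},\qquad
\call^*_\Sigma=\frac{L^\Sigma(s,\Pi,\Ad)\prod_{v\in\Sigma}\zeta_v(s)^n}{\prod_{v\in\Sigma}\ga_v(s,1)}\bigg|_{s=0}.
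\end{equation}
Here $\ga_v(s,\chi)=\prod_{i<j}\ga(s,\chi_v\beta_{v,i}/\beta_{v,j})$, for the standard additive character of $\A_F/F$. Thus $\call_{S_p}(\chi)$ is the modified $L$-value of Coates--Perrin-Riou, and $\call^*_{S_p}\neq0$ is the value at $\chi=1$ with the trivial zeros removed. We call $\Omega(\Pi)=\call^*_{S_p}/\fc$ the \emph{congruence period}. With this period, the conjectures of \cite{CPR,Greenberg} read as follows (cf. \cite{Hida}).

\begin{Conj}\label{Conj}
There is $L_p\in\calo[[\Gamma]]$ with $\chi(L_p)=\call_{S_p}(\chi)/\Omega(\Pi)$ for all finite order characters $\chi$ of $\Gamma$. The module $X_\infty$ is torsion, and $L_p$ generates its characteristic ideal.
\end{Conj}
The conjecture requires a convention for the action of $\Gamma$ on a dual. Our results do not depend on it.

\subsection{Main results}
\begin{Thm}\label{Thm:main}
Under Assumption \ref{Ass}, the following hold.
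\begin{enumerate}
\item The element $L_p\in\calo[[\Gamma]]$ exists.
\item For every $m\geq0$,
\[
\len\Sel(F_m)=\len\Sel(F)+\sum_{\chi^{p^m}=1,\ \chi\neq1}\val\chi(L_p).
\]
\item $X_\infty$ is torsion, $\mu(X_\infty)=\mu(L_p)$ and $\lam(X_\infty)=\lam(L_p)$.
\end{enumerate}
\end{Thm}

Part (2) is the $p$-part of the Bloch--Kato formula over $F_m$, with the period $\Omega(\Pi)^{p^m}$. It can also be stated with no period at all. Let $D_m$ be the discriminant of the $m$-th cyclotomic layer over $\qq$, and put $\kappa=\sum_\tau\sum_{i<j}(\xi_{\tau,i}-\xi_{\tau,j}+j-i-\frac12)$.

\begin{Thm}\label{Thm:period}
Under Assumption \ref{Ass}, the ratio $\Omega(\Pi_m)/\Omega(\Pi)^{p^m}$ is a $p$-adic unit. Equivalently,
\[
\len\Sel(F_m)-p^m\len\Sel(F)=\val\left(D_m^{\kappa}\,\frac{L(0,\Pi_m,\Ad)}{L(0,\Pi,\Ad)^{p^m}}\right).
\]
\end{Thm}

\begin{Rem}
We do not prove the equality of ideals in Conjecture \ref{Conj}. Theorem \ref{Thm:main} plays the role that the analytic class number formula plays for class groups: a divisibility in either direction, even after inverting $p$, now implies the integral conjecture.
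\end{Rem}

\subsection{The relative trace formula}
Let $X=\{\ga\in\Res_{E/F}\GL_n:\ga\ov\ga=1\}$ and $H=\GL_{n,F}$. We write $F_n$ for row vectors. For a test function $\phi$ on $X(\A)\times\A_n$, where $\A=\A_F$, consider
\begin{equation}\label{eqn:RTF}
I(s,\chi)=\int_{H(F)\backslash H(\A)}\sum_{\ga\in X(F)}\sum_{0\neq w\in F_n}\phi(h^{-1}\ga h,wh)\,(\eta\chi)(\det h)|\det h|^s\,dh .
\end{equation}
For $s=0$ and $\chi=1$ this matches the trace formula of a definite unitary group. To our knowledge this group version of Xiao's comparison is due to Lu \cite{Lu}, and its derivative in $s$ is studied by Chen--Lu--Zhang \cite{CLZ}; we prove the case that we need. For general $\chi$, the spectral side contains the ratios $L(0,\Ad\otimes\chi)/L(0,\Ad)$. The geometric side is a finite sum of Stickelberger elements of totally real algebras of degree $n$. So for a finite abelian $p$-extension of $F$ with group $\calg$, suitably ramified, the twisted values divided by $\Omega(\Pi)$ form an element $\Theta\in\calo[\calg]$.

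\subsection{A trace formula for residues}
As in \cite{TU}, a period relation follows once the twisted $L$-values are known to be both integral and non-zero modulo $\vp$. The non-vanishing is the main difficulty.

The element $\Theta$ has a trivial zero of order $r=n|\Sigma|$, where $\Sigma$ is the set of ramified places. By Gross's refined class number formula, its leading term is a sum of orbital integrals weighted by regulators modulo $p$. Theorem \ref{Thm:residue} identifies this sum with the trace of an $r$-fold product of derivatives of $U$-operators. That trace is a Grothendieck residue on the Hecke algebra, in the form given by Lipman \cite{Lipman}. If the $U$-operators generate the Hecke algebra, local duality shows that the residue is non-zero. We arrange this by adding auxiliary primes to $\Sigma$.

\subsection{The organization of the paper}
Section \ref{s:prelim} fixes notation and recalls known results. Part \ref{Part1} treats \eqref{eqn:RTF}: orbital integrals in \S\ref{s:orb}, relative characters in \S\ref{s:char}, and the comparison in \S\ref{s:comp}. Part \ref{Part2} contains the residue formula (\S\ref{s:res}), the non-vanishing theorem (\S\ref{s:def}), and the proofs of the main theorems (\S\ref{s:proof}).

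\section{Preliminaries}\label{s:prelim}

\subsection{Fields and measures}
The representations $\Pi_m$ exist by \cite{AC} and inherit Assumption \ref{Ass}, except that $p$ ramifies in $F_m$. Indeed $p\nmid 2n$, residue cardinalities do not change modulo $p$, and $\ov\rho(G_E)$ has no quotient of order $p$. Until the end of \S\ref{s:def} we use only two consequences of $p$ being unramified: $[E(\mu_p):E]=p-1$, and $S_p$ is totally ramified in $F_\infty$. \emph{So these sections apply to every layer.} We enlarge $\calo$ freely.

Let $G$ be the unitary group of the standard Hermitian lattice $\calo_E^n$. For each split $v$ we choose a place of $E$ above it. This identifies $G(F_v)$ and $X(F_v)$ with $\GL_n(F_v)$ and defines $\Pi_v$. The groups $G(F_\infty^{\mathrm{arch}})=G(F\otimes\rr)$, $G(\calo_v)$, $H(\calo_v)$ and the maximal compact subgroups of centralizers have volume $1$. Since $E/F$ is unramified, $\eta$ extends to a unitary idele class character $\mu$ of $E$ that is unramified at all finite places. We fix one.

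\subsection{Level structure}\label{ss:level}
A \emph{Taylor--Wiles place} is a split place $q\notin S\cup S_p$, of norm $1$ modulo $p$, at which $\ov\rho(\Frob_q)$ has $n$ distinct eigenvalues in $k$. We order them, and with them the inducing characters $\beta_{q,i}$ of $\Pi_q$. From now on $\Sigma=S_p\sqcup Q$, for a finite set $Q$ of such places, and \eqref{eqn:L} is used for this $\Sigma$. Put $r=n|\Sigma|$, and number the pairs $(v,i)$ from $1$ to $r$.

Let $\A^\times/F^\times\to\calg$ be a homomorphism to a finite abelian $p$-group, unramified outside $\Sigma$. The letter $\chi$ denotes a character of $\calg$, and $\mathcal I\subset\calo[\calg]$ is the augmentation ideal. Fix $c\geq1$ such that $1+\vp_v^c\calo_v$ maps trivially to $\calg$ for all $v\in\Sigma$.

Let $T$, $N$, $\ov N$ be the diagonal, upper unipotent and lower unipotent subgroups of $\GL_n$. For $v\in\Sigma$, let $C_v\subset\GL_n(\calo_v)$ be the group of matrices that are diagonal modulo $\vp_v^c$, and put $C=\prod C_v$. The elements $t_{v,i}=\mathrm{diag}(\vp_v1_i,1_{n-i})$, or $t_1,\dots,t_r$, generate a monoid $T^+$. Put $t_0=t_1\cdots t_r$ and $f_t=\vol(C)^{-1}\bfun_{CtC}$. We use two standard consequences of the Iwahori decomposition of $C$.
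\begin{enumerate}
\item[(a)] $f_t*f_{t'}=f_{tt'}$ for $t,t'\in T^+$. The projection $NT\ov N\to T$ is multiplicative on the monoid $CT^+C$, modulo $\prod_v (1+\vp_v^c\calo_v)^n$.
\item[(b)] If $t\in t_0T^+$, every element of $CtC$ is $C$-conjugate to an element of $tT(\calo_\Sigma)$. The entries of $\ga\in tT(\calo_\Sigma)$ have distinct valuations, so $\{h:h^{-1}\ga h\in CtC\}=T(F_\Sigma)C$.
\end{enumerate}

For $v\in S$, let $(J_v,\lam_v)$ be a maximal simple type in $\Pi_v$ \cite[Ch.~6]{BK}. It occurs exactly in the unramified twists of $\Pi_v$, with multiplicity one. These twists are compactly induced from extensions of $\lam_v$ to a group $\mathbf J_v=\vp_J^{\zz}J_v$. There is a lattice chain whose members are fixed by $J_v$ and shifted one step by $\vp_J$, and $\ord_v\det\vp_J$ is the number of unramified self-twists of $\Pi_v$. The \emph{type function} $\vol(J_v)^{-1}\Tr\lam_v^\vee\cdot\bfun_{J_v}$ is a cusp form, so its non-elliptic regular orbital integrals vanish.

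\subsection{Automorphic forms}\label{ss:forms}
Let $K=C\times\prod_SJ_v\times\prod_{v\notin S\cup\Sigma}G(\calo_v)$ and $W=W_\xi\otimes\bigotimes_S\lam_v^\vee$, with $W_\xi$ the algebraic representation of highest weight $\xi$, all over $\calo$. For an $\calo$-algebra $R'$, set
\[
\cala(R')=\{\varphi:G(F)\backslash G(\A_f)\to W\otimes R'\ :\ \varphi(gx)=x^{-1}\varphi(g)\text{ for }x\in K\}.
\]
As $[E(\mu_p):E]>n$, the group $G(F)$ has no element of order $p$. Hence $\cala(R')=\cala(\calo)\otimes R'$.

Let $w_0$ be the long Weyl element. We let $x\in CtC$ act on $W$ by $(w_0\xi)(t)^{-1}\xi(x)$, which is integral, and put $U_t\varphi(g)=\sum_{x\in CtC/C}x\varphi(gx)$. Write $U_j=U_{t_j}$ for $0\le j\le r$. Let $\calh$ be the $\calo$-algebra generated by $U_1,\dots,U_r$ and the spherical Hecke algebras at the split places outside $S\cup\Sigma$.

We use the base change and multiplicity one theorems of Labesse \cite[5.3, 5.4, 5.9]{Labesse}. They match the automorphic representations of $G$ of weight $\xi$ that are unramified at the inert places and supercuspidal at some split place with the conjugate self-dual cuspidal representations of $\GL_n(\A_E)$ having these properties. The components at split places agree, and each multiplicity is one. So
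\begin{equation}\label{eqn:decomp}
\cala(\cc)=\bigoplus_{\Pi_1}\bigotimes_{v\in\Sigma}\Pi_{1,v}^{C_v},
\end{equation}
where $\Pi_1$ runs over those that are unramified outside $S\cup\Sigma$ and contain the types. They are tempered \cite{Caraiani}.

An ordering $\beta$ of the inducing characters of $\Pi_\Sigma$ gives the eigenvalue $U_t(\Pi)=(w_0\xi)^{-1}\delta_B^{-1/2}\beta(t)$, where $\delta_B$ is the modulus character. Ordinarity says that this is a unit for one ordering. For that ordering, $v\mid p$, $i<j$ and $a\in F_v^\times$, we get
\begin{equation}\label{eqn:slopes}
\val\frac{\beta_{v,j}(a)}{\beta_{v,i}(a)}=\sum_{\tau\mid v}(\xi_{\tau,n+1-j}-\xi_{\tau,n+1-i}+j-i)\val\tau(a).
\end{equation}
Thus $\beta_v$ is regular for every $v\in\Sigma$, and the generalized eigenspace of $(\Pi,\beta)$ in \eqref{eqn:decomp} is a line. Let $\fm\subset\calh$ be the associated maximal ideal.

\subsection{Stickelberger elements}
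Let $L$ be a totally real \'etale $F$-algebra of degree $n$ in which $\Sigma$ splits completely. Label its places above $\Sigma$ by the pairs $(v,i)$. An element $u\in EL$ then has components $u_{v,i}\in F_v$. The $\Sigma$-units of $EL$ of norm $1$ to $L$ form a group $\Lambda_L$ of rank $r$. Choose a basis $u^1,\dots,u^r$ modulo torsion such that
\[
\Reg(L):=\det(\ord_v u^j_{v,i})>0 .
\]
For a homomorphism $\psi:\calg\to k$, with local components $\psi_v:F_v^\times\to k$, put $\Reg_\psi(L)=\det(\psi_v(u^j_{v,i}))$. Define $\theta_L$ by $\chi(\theta_L)=L^\Sigma(0,\eta\chi\circ\Nm_{L/F})$, and write $\eta_L=\eta\circ\Nm_{L/F}$.

\begin{Thm}[\cite{DR}; \cite{DK,BBDS,DKS}]\label{Thm:Gross}
We have $\theta_L\in\mathcal I^r$. The rational number $L(0,\eta_L)/\Reg(L)$ is $p$-integral, and
\[
\theta_L\equiv\pm\frac{L(0,\eta_L)}{\Reg(L)}\det([u^j_{v,i}]-1)\pmod{\mathcal I^{r+1}}.
\]
Here $[\,\cdot\,]$ is the map $F_v^\times\to\calg$, and the sign depends only on $r$.
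\end{Thm}
For a field $L$ this is the higher rank form of Gross's conjecture \cite{Gross}, pushed forward to $\calg$; see \cite[\S1.1]{DKS}. The general case follows by taking products. No smoothing set appears, because $\omega$ has order at least $(p-1)/n>2$ on $G_L$, so that there is a smoothing prime whose factor is a unit.

Suppose that $\calg$ is a product of cyclic groups of order greater than $r$. Then $1+\psi Y$ lifts to a character with values in $k[Y]/(Y^{r+1})$. Taking the coefficient of $Y^r$ gives an $\calo$-linear map
\[
D_\psi:\mathcal I^r/\mathcal I^{r+1}\to k,\qquad\textstyle\prod_i(g_i-1)\mapsto\prod_i\psi(g_i).
\]
If $D_\psi(x)\neq0$, then the image of $x$ in $k[\calg]/\mathcal I^{r+1}$ is non-zero.

\part{The mirabolic trace formula with a character}\label{Part1}

\section{Orbital integrals}\label{s:orb}

A pair $(\ga,w)\in X(F)\times F_n$ is \emph{strongly regular} if the characteristic polynomial $P$ of $\ga$ is separable and $\delta(\ga,w)=\det(w,w\ga,\dots,w\ga^{n-1})\neq0$. Complex conjugation preserves $E[\ga]$. Its fixed algebra $L_P$ is \'etale of degree $n$ over $F$, and $T_\ga=L_P^\times$ is the centralizer of $\ga$ in $H$. Since $w$ identifies $L_P$ with $F_n$, the group $H(F)$ acts simply transitively on the strongly regular pairs with a given $P$. Every separable conjugate-reciprocal $P$ occurs.

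The transfer factors $\Delta_v=\mu_v(\delta(\ga,w))$ have product $1$. Put
\[
\Orb_v(s,\chi)=\Delta_v\int_{H(F_v)}\phi_v(h^{-1}\ga h,wh)(\eta\chi)_v(\det h)|\det h|^sdh,\qquad
\Orb_v^\natural=\frac{\Orb_v(s,\chi)}{L_v(s,\eta\chi\circ\Nm_{L_P/F})}.
\]
By Tate's thesis, $\Orb_v^\natural$ is entire. Reversing the rows of $\delta$ gives
\begin{equation}\label{eqn:delta}
\delta/\ov\delta=(-1)^{n(n-1)/2}\det(\ga)^{n-1}.
\end{equation}
So at a split place $\Delta_v$ is an unramified character of $\det\ga$.

We attach $\phi_v$ to functions $f_v$ on $G(F_v)$ and $\Phi_v$ on $F_{v,n}$ as follows. For split $v$, take $\phi_v=\Delta_v^{-1}f_v\otimes\Phi_v$. For inert $v$, we only allow $f_v=\bfun_{G(\calo_v)}$ and $\Phi_v=\bfun_{\calo_{v,n}}$, and take $\phi_v=\bfun_{X(\calo_v)}\otimes\Phi_v$. Let $\SO(f_v,P)$ be the stable orbital integral.

\subsection{Finite places}
\begin{Lem}\label{Lem:fin}
Let $v$ be finite.
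\begin{enumerate}
\item $\Orb_v^\natural(0,1)=\Phi_v(0)\SO(f_v,P)$.
\item Let $v\notin\Sigma$. Let $f_v$ be spherical and $\calo$-valued, or a type function, and let $\Phi_v$ be the indicator function of a lattice stable under $H(\calo_v)$, respectively $J_v$. Then there is an element of $\calo[\calg]$ whose value at each $\chi$ is $\Orb_v^\natural(0,\chi)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For split $v$, integrate first over $T_\ga$. The normalized Tate integral equals $\Phi_v(0)$ at $s=0$.

For inert $v$ we use the fundamental lemma of \cite{Xiao} and \cite[\S9.2]{LXZ}, which rests on \cite{Yun,BP}. It is the same identity for invertible regular semi-simple elements of $\mathfrak{gl}_n(F_v)$ and of the space of Hermitian matrices, the test functions being the indicator functions of the integral points. We may assume that $P$ is integral, as otherwise both sides vanish. By Assumption \ref{Ass}(1) there are $\zeta$ of norm $1$ with $P(\zeta)$ a unit, and a unit $\epsilon$ with $\ov\epsilon=-\epsilon$. The equivariant map $\ga\mapsto x=\epsilon(\ga+\zeta)(\ga-\zeta)^{-1}+a$ takes $X$ to $\mathfrak{gl}_n$ and $G$ to the Hermitian matrices. Choose $a\in\calo_v$ so that $x$ is invertible. Since $\calo_{E_v}[x]=\calo_{E_v}[\ga]$, the map preserves integrality and the valuation of $\delta$. This gives (1).

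(2) Let $K'$ be $H(\calo_v)$ or $J_v$, and put $z=(\eta\chi)_v(\vp_v)|\vp_v|^s$. The integral is a sum over $H(F_v)/K'$ of terms $a(h)\Phi_v(wh)z^{\ord\det h}$, with $a$ an $\calo$-valued, left $T_\ga$-invariant function. Let $\pi_1,\dots,\pi_l$ be uniformizers of the factors of $L_{P,v}$. The group they generate acts freely on the support of $a$, with finitely many orbits. The function $b\mapsto\Phi_v(w\pi^bh)$ on $\zz^l$ vanishes if some $b_i\ll0$, and is independent of $b_i$ for $b_i\gg0$. So multiplying the sum by $\prod_i(1-z^{\ord\det\pi_i})$, which is the inverse $L$-factor, gives an element of $\calo[z^{\pm1}]$.
\end{proof}

For $v\in\Sigma$, put $\Phi_{v,\chi}(x)=\prod_i\chi_v^{-1}(x_i)\bfun_{\calo_v^\times}(x_i)$. It transforms under $C_v$ by $\chi_v^{-1}\circ\det$.

\begin{Lem}\label{Lem:Sigma}
Take $f_\Sigma=f_t$ with $t\in t_0T^+$, and $\Phi_v=\Phi_{v,\chi}$ for $v\in\Sigma$. Then $\phi_\Sigma$ is supported on strongly regular pairs. If $\ga$ is conjugate into $tT(\calo_\Sigma)$, then $\SO(f_t,P)=1$ and $\prod_{\Sigma}\Orb_v(0,\chi)=\chi(g)$ for some $g\in\calg$ independent of $\chi$. Otherwise both vanish.
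\end{Lem}
\begin{proof}
By \S\ref{ss:level}(b), a pair in the support is $C$-conjugate to one with $\ga\in tT(\calo_\Sigma)$ and $w=(1,\dots,1)$. For such a pair the integrand is supported on $C$, where it is constant, and $\prod_\Sigma\Orb_v=1$. Conjugating the pair multiplies the value at $s=0$ by $\chi$ of a determinant. The claim on $\SO$ also follows from (b).
\end{proof}

\subsection{Real places}
Gaussian test functions for the Jacquet--Rallis comparison are built from Mathai--Quillen forms in \cite{MSY}. We use the same idea. Note that $L_P$ splits at a real place exactly when all roots of $P$ lie on the unit circle.

\begin{Lem}\label{Lem:arch}
For real $v$ there is $\phi_v^\circ\in C_c^\infty(X(\rr))\otimes\mathcal S(\rr_n)$ such that $\Orb_v^\natural(0,1)$ is $1$ if $L_P$ splits at $v$, and $0$ otherwise.
\end{Lem}
\begin{proof}
Write $\mu_v(z)=(z/|z|)^a$ with $a$ odd, and let $D=H(\rr)/\mathrm O(n)$ be the space of Euclidean metrics. By Mostow's decomposition, $(u,Y)\mapsto ue^{2iY}\ov u^{-1}$ identifies $\mathrm U(n)\times_{\mathrm O(n)}\mathfrak{so}_n$ with $X(\rr)$. So
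\[
D\times X(\rr)=H(\rr)\times_{\mathrm O(n)}X(\rr)
\]
is an equivariant Euclidean vector bundle. Its zero section $Z$ is the set of $(x,\ga)$ with $\ga$ unitary for $x$. As $H(\rr)$ acts properly, there is an invariant Thom form, with values in the orientation system and supported in a disc bundle. As a current it equals $\delta_Z$ plus the differential of an invariant locally integrable form with support in the same disc bundle.

The group $\mathrm O(n)$ acts on the top exterior power of $\mathfrak{so}_n$ by $\det^{n-1}$. Hence $\sgn(\det h)^{n-1}\det(u)^{-a(n-1)}$ is a section of the complexified orientation system. Its square is $\det(\ga)^{-a(n-1)}$, so it is locally constant on each slice $D\times\{\ga\}$. Multiplying the Thom form by it and restricting to the slice, we obtain a closed form $\alpha(\ga)$ on $D$ of degree $n(n-1)/2$. Let $\alpha'(w)$ be the pullback, along the constant section $w$, of the Mathai--Quillen Thom form of the tautological Euclidean bundle $D\times\rr_n$. It is a closed $n$-form, Schwartz in $w$.

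Let $\phi(\ga,w)$ be the value of $\alpha(\ga)\wedge\alpha'(w)$ at the base point. The forms $\alpha$, $\alpha'$ and the orientation of $D$ transform under $H(\rr)$ by the powers $n-1$, $1$ and $n+1$ of $\sgn\circ\det$. Therefore, for a suitable Haar measure,
\[
\Delta_v^{-1}\Orb_v(s,1)=\int_D\alpha(\ga)\wedge\alpha'(w)|\det|^s .
\]

Let $D_\ga$ be the intersection of the slice with $Z$. It is empty unless $L_P$ splits. If $L_P$ splits, it is the flat of metrics for which the eigenlines of $\ga$ are orthogonal. The intersection is then transverse: for $\ga=\mathrm{diag}(e^{i\vartheta_j})$, the derivative from symmetric to skew matrices multiplies the $(j,l)$ entry by $\pm\sin((\vartheta_j-\vartheta_l)/2)$. Hence $\alpha(\ga)=\varepsilon\,\delta_{D_\ga}+d\alpha''$, where $\varepsilon^2=\det(\ga)^{-a(n-1)}$, and $\alpha''$ is locally integrable, $T_\ga$-semi-invariant and compactly supported modulo $T_\ga$. For $\mathrm{Re}(s)\gg0$, Stokes' theorem gives
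\[
\Delta_v^{-1}\Orb_v(s,1)=\varepsilon\int_{D_\ga}\alpha'(w)|\det|^s\ \pm\ s\int_D\alpha''\wedge\alpha'(w)\wedge d\log|\det|\cdot|\det|^s .
\]
Integrating first over $T_\ga$ shows that the last integral is an entire multiple of the local $L$-factor. So the second term does not contribute to $\Orb_v^\natural(0,1)$. This settles the non-split case.

On $D_\ga$, the form $\alpha'(w)$ is $\prod_je^{-\pi x_j^2}dx_j$, where the orthonormal coordinates $x_j$ of $w$ run over one orthant. The $L$-factor is $1$ at $s=0$, so $\Orb_v^\natural(0,1)=\pm2^{-n}\varepsilon\Delta_v$. By transversality this is continuous in $P$, and by \eqref{eqn:delta} its fourth power is constant. The space of $n$-element subsets of the circle is connected. So the value is a non-zero constant, and we rescale $\phi$.
\end{proof}

From now on $\phi_\infty=\Tr\xi(\ga)\prod_{v\mid\infty}\phi_v^\circ$ and $f_\infty=\Tr\xi$. Note that $\chi_\infty=1$.

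\section{Local relative characters}\label{s:char}

Let $v$ be split and $\pi$ a unitary generic representation of $\GL_n(F_v)$. Let $Z(s,W,W',\Phi,\chi)$ be the Rankin--Selberg integral for $\pi\times\pi^\vee\otimes\chi_v$. Let $Z^\natural(W,W',\Phi,\chi)$ be the value at $s=0$ of its quotient by $L(s,\pi\times\pi^\vee\otimes\chi_v)$.

For $\chi=1$, the integral at $s=1$ is $\widehat\Phi(0)$ times a non-degenerate invariant pairing \cite[App.~A]{FLO}. By the local functional equation, $Z^\natural(W,W',\Phi,1)=\Phi(0)[W,W']$ for such a pairing $[\,,\,]$. For an operator $x=\sum_i[\,\cdot\,,W_i']W_i$ on $\pi$, set
\[
I_\pi(x,\Phi,\chi)=\sum_iZ^\natural(W_i,W_i',\Phi,\chi).
\]
Then $I_\pi(x,\Phi,1)=\Phi(0)\Tr x$. Twisting $\pi$ by a character does not change $I_\pi$.

\begin{Lem}\label{Lem:sc}
Let $v\in S$, and let $f_v$ be the type function. After conjugating the type, there is a $J_v$-stable lattice whose indicator function $\Phi_v$ satisfies $I_\pi(\pi(f_v),\Phi_v,\chi)=1$ for all $\chi$ and all $\pi$ containing $\lam_v$.
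\end{Lem}
\begin{proof}
By Frobenius reciprocity and uniqueness of the Whittaker model, the Whittaker functions of type $\lam_v$ are supported on one double coset $Ng\mathbf J_v$. Conjugate so that $g=1$. The sum $\sum W_iW_i'$ over dual bases of $\lam_v$ and $\lam_v^\vee$ is then a constant multiple of $\bfun_{N\mathbf J_v}$. Take the smallest lattice in the chain that contains $(0,\dots,0,1)$. With $z=\chi_v(\vp_v)|\vp_v|^s$, the integral is a constant times
\[
\sum_{a\geq0}z^{a\ord\det\vp_J}=L(s,\pi\times\pi^\vee\otimes\chi_v).
\]
So $I_\pi$ is independent of $\chi$, and for $\chi=1$ it is $\Tr\pi(f_v)=1$.
\end{proof}

\begin{Lem}\label{Lem:ps}
Let $v\in\Sigma$, and let $e_\beta$ be the projector onto the $\beta_v$-eigenline in $\Pi_v^{C_v}$. Then
\[
I_{\Pi_v}(e_\beta,\Phi_{v,\chi},\chi)=\frac{\ga_v(s,1)\,L_v(s,\Ad)}{\ga_v(s,\chi)\,L_v(s,\Ad\otimes\chi)\,\zeta_v(s)^n}\bigg|_{s=0}.
\]
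\end{Lem}
\begin{proof}
Realize $\Pi_v$ and $\Pi_v^\vee$ as the normalized inductions of $\beta$ and $(\beta_n^{-1},\dots,\beta_1^{-1})$ from $\ov B=T\ov N$. Let $\varphi$, $\varphi'$ be the $C_v$-fixed vectors supported on $\ov BC_v$ and $\ov Bw_0C_v$, with value $1$ at $1$ and $w_0$. The Iwahori decomposition shows that they are eigenvectors, with eigenvalue $\delta_B^{-1/2}\beta(t)$, of $f_t$ and of its transpose. So $e_\beta=[\,\cdot\,,\varphi']\varphi/[\varphi,\varphi']$.

By Li--Liu--Su--Sun \cite[Thm.~1.6(a)]{LLSS}, for $0<\mathrm{Re}(s)<1$,
\[
\ga_v(s,\chi)Z(s,W_\varphi,W_{\varphi'},\Phi,\chi)=\int\varphi(g)\varphi'(w_0g)\Phi((1,\dots,1)g)\chi_v(\det g)|\det g|^sdg .
\]
Their base point of the open orbit differs from ours by an element of $\GL_n(\zz)$, and their sign is $1$ because all our characters are trivial on $-1$. The function $\varphi(g)\varphi'(w_0g)$ is the indicator function of $T(F_v)C_v$. So the integral is $\vol(C_v)$ for $\Phi=\Phi_{v,\chi}$. It is $\vol(C_v)\zeta_v(s)^n$ for $\chi=1$ and $\Phi=\bfun_{\calo_{v,n}}$, and this second case computes $[\varphi,\varphi']$. Take the quotient.
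\end{proof}

\section{Comparison of trace formulas}\label{s:comp}

Fix distinct $v_1,v_2\in S$. In this section $f_{v_1}$ is always the type function. Put $c_F=2^{1-n[F:\qq]}$.

\subsection{Geometric expansions}
Let $P$ be separable with $L_P$ totally real. The elements of $G(F)$ with characteristic polynomial $P$ contribute
\begin{equation}\label{eqn:tau}
\tau_P=c_F\,L(0,\eta_{L_P})\,\Tr\xi(P)\prod_{v\nmid\infty}\SO(f_v,P)
\end{equation}
to the trace of $f$ on $L^2(G(F)\backslash G(\A))$. Indeed, if $P$ is reducible, both sides vanish because of $v_1$. Otherwise $L=L_P$ is a field. The conjugacy classes with polynomial $P$, local or global, correspond to the classes $a\in L^\times/\Nm(EL)^\times$ for which $\Tr_{EL/E}(ax\ov y)$ is isometric to the standard form. Comparing discriminants, an adelic family of such classes satisfies $\eta_L(a)=1$. So it comes from a unique global class, and that class has the required isometry type by the Hasse principle. Finally, the class number formula gives the volume $c_FL(0,\eta_L)$ for the centralizer (cf. \cite[\S2.4]{LXZ}).

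Suppose that only strongly regular pairs contribute to \eqref{eqn:RTF}. Finitely many $P$ meet the support. Unfolding for $\mathrm{Re}(s)>1$ gives
\begin{equation}\label{eqn:geom}
I(s,\chi)=\sum_P\prod_v\Orb_v(s,\chi),
\end{equation}
and each term is a completed Hecke $L$-function times finitely many factors $\Orb_v^\natural$.

For $h\in\calh$, let $f$ be the function that gives the operator $hU_0$ on $\cala(\cc)$. In particular $f_v$ is the type function for $v\in S$. Take $\Phi_v=\Phi_{v,\chi}$ on $\Sigma$, the function of Lemma \ref{Lem:sc} on $S$, and $\bfun_{\calo_{v,n}}$ elsewhere. We write $I_h(s,\chi)$ and $\tau_P(h)$ for these choices. For every $P$ that contributes, $\Sigma$ splits completely in $L_P$. We label the places above $v$ by decreasing valuation of the roots of $P$.

\begin{Prop}\label{Prop:geom}
There is $\mathbf I(h)\in\mathcal I^r$ with $\chi(\mathbf I(h))=c_FI_h(0,\chi)$ for all $\chi$. When $D_\psi$ is defined,
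\[
D_\psi\mathbf I(h)=\pm\sum_P\frac{\tau_P(h)}{\Reg(L_P)}\Reg_\psi(L_P).
\]
\end{Prop}
\begin{proof}
By Lemma \ref{Lem:Sigma}, \eqref{eqn:geom} applies. The Euler factors at $\Sigma$ are absent, which removes any pole of the completed $L$-function at $s=0$. So by Lemma \ref{Lem:arch}, only totally real $L_P$ contribute at $s=0$. The number $(w_0\xi)(t)^{-1}\Tr\xi(\ga)$ is integral for $\ga\in tT(\calo_\Sigma)$. Lemmas \ref{Lem:fin}(2) and \ref{Lem:Sigma} now give $\mathbf I(h)=\sum_P\theta_{L_P}o_P$ with $o_P\in\calo[\calg]$. By Lemmas \ref{Lem:fin}(1) and \ref{Lem:Sigma}, the augmentation of $o_P$ is $\tau_P(h)/L(0,\eta_{L_P})$. Apply Theorem \ref{Thm:Gross}.
\end{proof}

\subsection{Spectral expansions}
\begin{Prop}\label{Prop:spec}
Suppose that $h\in\calh$ acts on $\cala(\cc)$ as a scalar $a$ times the projector onto the $(\Pi,\beta)$-eigenline. Then there is $g\in\calg$ such that, for all $\chi$,
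\[
\chi(\mathbf I(h))=\chi(g)\,a\,U_0(\Pi)\,\call_\Sigma(\chi)/\call_\Sigma^* .
\]
\end{Prop}
\begin{proof}
We first allow arbitrary data at the split places, with $f_{v_1}$ fixed. For a function $\phi'$ on $X(\A)$ occurring in $\phi$, the series $g\mapsto\sum_\ga\phi'(g^{-1}\ga\ov g)$ is the $H$-period, in one variable, of an automorphic kernel on $\GL_n(\A_E)$. This kernel is cuspidal because of $v_1$. So the series is a rapidly convergent sum of its components in $H$-distinguished cuspidal representations $\Pi'$. Write $\Pi'=\Pi_1\otimes\mu^{n-1}$, so that $L(s,\Pi',\As\otimes\eta\chi)=L(s,\Pi_1,\Ad\otimes\chi)$.

By \cite{Flicker}, $\Pi'$ is $(H,\eta\chi)$-distinguished only if this function has a pole at $s=1$. There is no such pole. For $\chi=1$, the simple pole of $L(s,\Pi'\times\Pi'^\vee)$ already belongs to $L(s,\Pi',\As)$. For $\chi\neq1$, a pole would force $\Pi'\simeq\Pi'\otimes\chi\circ\Nm$, which is impossible as $p\nmid2n$. Thus the Eisenstein series in \eqref{eqn:RTF} contributes no pole, and $I(0,\chi)=\sum I_{\Pi_1}(0,\chi)$ converges absolutely. Also, by non-vanishing at $s=1$ and the functional equation \cite{Shahidi}, the completed function $\Lambda(s,\Pi_1,\Ad\otimes\chi)$ is holomorphic and non-zero at $s=0$.

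Flicker's unfolding \cite{Flicker} writes $I_{\Pi_1}(s,\chi)$ as an Euler product. At a split place, the local vector in $\Pi'_v\otimes\Pi'^\vee_v$ is proportional to $\Pi_{1,v}(f_v)$, by Schur's lemma. At an inert place it is spherical. The archimedean factor does not depend on $\chi$. So if the data are spherical outside $S\cup\Sigma$,
\begin{equation}\label{eqn:factor}
I_{\Pi_1}(0,\chi)=\chi(g)\,m(\Pi_1)\,\frac{\Lambda(0,\Pi_1,\Ad\otimes\chi)}{\Lambda(0,\Pi_1,\Ad)}\prod_{v\in S\cup\Sigma}I_{\Pi_{1,v}}(\Pi_{1,v}(f_v),\Phi_v,\chi)\prod_{\substack{v\notin S\cup\Sigma\\ \text{split}}}\Tr\Pi_{1,v}(f_v).
\end{equation}
Here $g$ comes from the conductor of the additive character outside $S\cup\Sigma$. The constant $m(\Pi_1)$ is independent of $\chi$ and of the data at the split places.

To find $m(\Pi_1)$, take $\chi=1$ and $\Phi_v=\bfun_{\calo_{v,n}}$ for all finite $v$, and let $f_{v_2}$ have regular elliptic support. Then every contributing $P$ is irreducible over $E$, so every $w\neq0$ gives a strongly regular pair and $\eta_{L_P}\neq1$. By \eqref{eqn:tau}, \eqref{eqn:geom} and Lemmas \ref{Lem:fin}(1) and \ref{Lem:arch}, $c_FI(0,1)$ is the trace of $f$ on $L^2(G(F)\backslash G(\A))$. A cuspidal representation of $\GL_n(\A_E)$ is determined by almost all of its components at split places \cite[Thm.~A]{Ram}. So linear independence of Hecke characters separates the terms. The character of a supercuspidal representation does not vanish on the regular elliptic set. Hence, for $\Pi_1$ containing the types, $c_Fm(\Pi_1)$ is $1$ if $\Pi_1$ has weight $\xi$ and $0$ otherwise.

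Return to the data attached to $h$. Only the $\Pi_1$ of \eqref{eqn:decomp} contribute, and $h$ kills all of them except $\Pi$. Insert Lemmas \ref{Lem:sc} and \ref{Lem:ps} in \eqref{eqn:factor}.
\end{proof}

\part{Proof of the class number formula}\label{Part2}

\section{The residue trace formula}\label{s:res}

Let $\psi:\calg\to k$ be a homomorphism. Put $A=k[s_1,\dots,s_r]/(s_1,\dots,s_r)^2$ and
\[
\Psi:T(F_\Sigma)\to A^\times,\qquad\Psi(t)=1+\sum_{v,i}s_{v,i}\,\psi_v(t_{v}^{(i)}),
\]
where $t_v^{(i)}$ is the $i$-th entry of $t_v$. By \S\ref{ss:level}(a), $\Psi$ extends multiplicatively to $CT^+C$. Let $\cala_\psi$ be defined like $\cala(A)$, with the action of this monoid on $W\otimes A$ multiplied by $\Psi$. It is an $\calh\otimes A$-module.

As $G(F)$ has no $p$-torsion, there is a function $b:G(F)\backslash G(\A_f)\to1+\fm_A$ with $b(gx)=\Psi(x_\Sigma)^{-1}b(g)$ for $x\in K$. Multiplication by $b$ identifies $\cala(k)\otimes_kA$ with $\cala_\psi$. So $\cala_\psi$ is free over $A$, and $U_j$ becomes $U_j+\sum_is_iU_j^{(i)}$ with $U_j^{(i)}\in\End_k\cala(k)$. For $h\in\calh$, define
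\[
\Res_\psi(h)=\sum_{\sigma\in S_r}\sgn(\sigma)\Tr\Big(U^{(1)}_{\sigma(1)}\cdots U^{(r)}_{\sigma(r)}\,h\ \Big|\ \cala(k)\Big).
\]

\begin{Thm}\label{Thm:residue}
For every $h\in\calh$,
\[
\Res_\psi(h)=\sum_P\frac{\tau_P(h)}{\Reg(L_P)}\Reg_\psi(L_P).
\]
\end{Thm}
\begin{proof}
We may assume that $h=h^\Sigma U_{t'}$ with $h^\Sigma$ spherical. Put $t=t't_0$. Call a pair $(gK,gyK)$ with $y\in CT^+C$ an \emph{edge}, and define $a_i$ on edges by
\[
\Psi(y)\,b(gy)/b(g)=1+\sum_is_i\,a_i(gK,gyK).
\]
Each $a_i$ is $G(F)$-invariant and additive along paths. The operator $U_j^{(i)}$ is the correspondence $U_j$ with its edges weighted by $a_i$.

The trace of $hU_0$ on $\cala(\calo)$ is a sum over $G(F)$-orbits of pairs $(\ga,x)\in G(F)\times G(\A_f)/K$ with $(x^{-1}\ga x)_\Sigma\in CtC$. Each orbit contributes a weight $\mathbf w(\ga,x^\Sigma)\in\calo$, divided by the order of its stabilizer. The weight is the product of $h^\Sigma(x^{-1}\ga x)$ and the trace on $W$, and it does not depend on $x_\Sigma$.

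For such a pair and $\sigma\in S_r$, \S\ref{ss:level}(a) gives a unique path from $x_\Sigma$ to $\ga x_\Sigma$ whose edges have types $t_{\sigma(1)},\dots,t_{\sigma(r)},t'$. Keeping the component $x^\Sigma$, let $x=x_0^\sigma,\dots,x_r^\sigma$ be its first vertices. Then $\Res_\psi(h)$ is the same sum modulo $\vp$, with the extra factor
\begin{equation}\label{eqn:cube}
\sum_\sigma\sgn(\sigma)\prod_{i=1}^ra_i(x^\sigma_{i-1},x^\sigma_i).
\end{equation}

Fix $(\ga,x^\Sigma)$, and let $\Lambda$ be its stabilizer in $G(F)$. It is a subgroup of finite index in $\Lambda_{L}$, where $L=L_P$. Choose $g_0$ with $g_0^{-1}\ga g_0\in tT(\calo_\Sigma)$. By \S\ref{ss:level}(b), the possible $x_\Sigma$ form the set $g_0T(F_\Sigma)C/C$. We identify it with $\zz^r$ through the basis $t_1,\dots,t_r$, which has the same orientation as the coordinates $\ord_vt_v^{(i)}$. The group $\Lambda$ acts on it by translations, through a lattice $\ov\Lambda$ of index $[\Lambda_L/\mathrm{tors}:\Lambda/\mathrm{tors}]\Reg(L)$. So $(\ga,x^\Sigma)$ contributes $\nu\Reg(L)$ to $\tau_P(h)$, where
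\[
\nu=\mathbf w(\ga,x^\Sigma)\,[\Lambda_L/\mathrm{tors}:\Lambda/\mathrm{tors}]\,/\,|\Lambda_{\mathrm{tors}}|\in\calo .
\]

By uniqueness, the paths above stay in $\zz^r$. They are the $r!$ simplices of the standard triangulation of the unit cube at $x$. Each $a_i$ is a $\ov\Lambda$-invariant $1$-cocycle on this triangulation of $\rr^r$. So the sum of \eqref{eqn:cube} over $\zz^r/\ov\Lambda$ is the value of $a_1\cup\dots\cup a_r$ on the fundamental class of the torus $\rr^r/\ov\Lambda$. This is the determinant of the periods of the $a_i$ on an oriented basis of $\ov\Lambda$.

Since $b$ is left $G(F)$-invariant, the period of $a_{v,i}$ along $u\in\Lambda$ is $\psi_v(u_{v,i})$. This is immediate when $g_0^{-1}ug_0\in T^+T(\calo_\Sigma)$, and such $u$ generate $\Lambda$. Hence $(\ga,x^\Sigma)$ contributes $\nu\Reg_\psi(L)$ to $\Res_\psi(h)$. Sum over $(\ga,x^\Sigma)$.
\end{proof}

\section{Deformation rings and non-vanishing}\label{s:def}

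\subsection{Selmer groups}
In this section $\Ad$, $\fb$, $\ft$ denote the reductions modulo $\vp$. Let $\mathfrak n$ be the nilradical of $\fb$. We record the local cohomology.

At $v\in S_p$, Assumption \ref{Ass}(3) gives $H^0(F_v,\Ad/\fb)=H^0(F_v,\mathfrak n)=H^2(F_v,\mathfrak n)=0$. So $H^1(F_v,\fb)$ embeds in $H^1(F_v,\Ad)$ and surjects onto $H^1(F_v,\ft)=\Hom(F_v^\times,\ft)$. We call the image of a class its \emph{diagonal part}. At $q\in Q$, let $\fb=\ft$ be the centralizer of Frobenius. Then $H^1(F_q,\Ad)=\Hom(F_q^\times,\ft)$.

At $v\in S$, every class is unramified, also with coefficients modulo higher powers of $\vp$. To see this, let $q_v$ be the residue cardinality. The eigenvalues of a generator of the pro-$p$ tame inertia are $p$-power roots of unity permuted by $x\mapsto x^{q_v}$. They are trivial, as $p\nmid q_v^a-1$ for $a\leq n$. So inertia acts through a group of order prime to $p$. The eigenvalues of Frobenius on the inertia invariants of $\Ad$ are $n$-th roots of unity, and none of them is congruent to $q_v^{\pm1}$.

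Suppose that $\psi_v\neq0$ for all $v\in\Sigma$. Let $\Sel_\psi\subset H^1(F,\Ad)$ consist of the classes that are unramified outside $\Sigma$ and that, at each $v\in\Sigma$, lie in $H^1(F_v,\fb)$ with diagonal part in $\ft\otimes\psi_v$. These conditions resemble the transverse conditions of Mazur--Rubin \cite{MR}. Let $\Sel_\psi^*\subset H^1(F,\Ad(1))$ be the dual Selmer group.

Both groups split according to $\Ad=\Ad^0\oplus\eta$, and on each summand they have the same dimension. This is the Greenberg--Wiles formula. The local term for $\Ad^0$ is $[F_v:\qq_p]\,n(n-1)/2$ at $v\mid p$ and $-n(n-1)/2$ at a real place \cite{BC}, and all other terms vanish.

\begin{Prop}\label{Prop:primes}
Let $\ell:\A^\times/F^\times\to\Gamma\simeq\zz_p$ be the reciprocity map. For each $N\geq1$ there are a set $Q$, of size bounded independently of $N$, idele class characters $\ell_q$ with values in $\zz/p^N$, and, after enlarging $k$, elements $a_q\in k$ for $q\in Q$, such that:
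\begin{enumerate}
\item each $q\in Q$ has norm $1$ modulo $p^N$;
\item $\ell_q$ is unramified outside $q$, surjective on $\calo_q^\times$, and trivial on $F_v^\times$ for $v\mid p$;
\item $\psi=\ell+\sum_qa_q\ell_q \pmod p$ is non-zero at each place of $\Sigma$, and $\Sel_\psi=0$.
\end{enumerate}
\end{Prop}
\begin{proof}
We add one place at a time. Given the current $\Sigma$, let $V\subset F^\times/F^{\times p^N}$ be the finite group of classes whose valuations outside $\Sigma$ are divisible by $p^N$. Suppose that $q$ splits completely in $E(\mu_{p^N},V^{1/p^N})$. Then a surjection $\calo_q^\times\to\zz/p^N$ extends to an idele class character $\ell_q$ that is unramified outside $q$ and \emph{trivial on $F_v^\times$ for all $v\in\Sigma$}. Indeed, the only obstruction is its restriction to $V$.

Let $M=E(\mu_{p^N},\ov\rho)$. Choose $\sigma_0\in G_{E(\mu_{p^N})}$ with $\ov\rho(\sigma_0)$ regular diagonal in $\SL_n(\mathbb F_p)$. The group $\Gal(M/F(\mu_{p^N}))$ has no quotient of order $p$. So some element of $G_M\sigma_0$ acts trivially on $V^{1/p^N}$, and Chebotarev's theorem gives a first place $q_1$. Start with $\psi=\ell+\ell_{q_1}$. At this stage $\dim\Sel_\psi\leq n+\dim H^1(G_{F,S\cup S_p},\Ad)$. It remains to show that one more place lowers a positive dimension.

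Take non-zero $z\in\Sel_\psi$ and $z^*\in\Sel_\psi^*$ with values in $Y$ and $Y(1)$, for one summand $Y\in\{\Ad^0,\eta\}$. The groups $H^1(\Gal(M/F),Y)$ and $H^1(\Gal(M/F),Y(1))$ vanish. For $\Ad^0$, use the normal subgroup $\SL_n(k_0)$, whose $H^0$ and $H^1$ vanish \cite{CPS}. For $\eta$, use that this subgroup is perfect, and that the $p$-part of the quotient is cyclotomic, hence central. So $z(G_M)$ and $z^*(G_M)$ span $Y$ and $Y(1)$ over $k$. Also $\psi(G_M)\neq0$, since $\psi$ ramifies at $q_1$.

Together with the Kummer map, we obtain a $G_F$-equivariant homomorphism
\[
(z,z^*,\psi,\mathrm{Kum}):G_M\to Y\oplus Y(1)\oplus k\oplus\Hom(V,\mu_{p^N}).
\]
No two of these $\zz_p[G_F]$-modules share a constituent. For the first two, note that some element of $G_E$ acts trivially on $\Ad$ but not on $\mu_p$, as $p-1>n$. Hence the image is the product of its four projections. The trace pairing is non-degenerate on $\ft\cap Y\neq0$. We can therefore choose $\sigma\in G_M\sigma_0$, trivial on $V^{1/p^N}$, with
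\begin{equation}\label{eqn:cheb}
\psi(\sigma)\neq0,\qquad\langle\mathrm{pr}_\ft\, z(\sigma),\mathrm{pr}_\ft\, z^*(\sigma)\rangle\neq0 .
\end{equation}
Let $q$ be a new place with Frobenius $\sigma$.

Replace $\psi$ by $\psi+a\ell_q$. The conditions at the old places do not change. Let $\Sel'$ be the Selmer group with no condition at $q$. Write the restriction of $z'\in\Sel'$ at $q$ as $x(z')\psi_q+y(z')\ell_q$, with $x,y:\Sel'\to\ft$. The old Selmer group is $\ker y$, and the new one is $\ker(y-ax)$. By global reciprocity, $y(\Sel')$ is orthogonal to $\mathrm{pr}_\ft\,z^*(\sigma)$. By \eqref{eqn:cheb}, $x(z)$ is not. So $x(\ker y)\not\subset\mathrm{im}\,y$, and $y-ax$ has larger rank than $y$ for all but finitely many $a\in\ov k$.
\end{proof}

\subsection{The residue is non-degenerate}
Let $R$ be the universal ring for polarized deformations of $\ov\rho$ \cite[\S2.2]{CHT} that have the multiplier of $\rho$, are unramified outside $S\cup\Sigma$, and preserve at each $v\mid p$ a flag lifting the ordinary one. Over $R$ there are $n$ diagonal characters at each $v\in\Sigma$. Dividing them by those of $\rho$ gives a character $\widetilde\beta:T(F_\Sigma)\to1+\fm_R$. The quotient $R_0$ of $R$ on which $\widetilde\beta$ is unramified does not depend on $Q$. If $\wp$ is the kernel of the map $R_0\to\calo$ given by $\rho$, then $\wp/\wp^2$ is dual to $\Sel(F)$.

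We use local-global compatibility in its usual form \cite[\S3.4]{CHT}, \cite[\S\S2.7, 3.1]{Geraghty}, \cite{Caraiani}. Replace $C$ by the kernel of its map to the $p$-part of $\prod_vT(\calo_v/\vp_v^c)$. Then $R$ acts on the $\fm$-part of the forms of this level, its image is generated by the spherical Hecke operators, and $U_t$ acts as $U_t(\Pi)\widetilde\beta(t)$ for $t\in T^+T(\calo_\Sigma)$. In particular $R_0$ acts on $\cala(\calo)_\fm$ through $\calh$.

\begin{Prop}\label{Prop:RT}
Suppose that $\Sel_\psi=0$. Then $R_0$ is a finite flat complete intersection over $\calo$, and $\cala(\calo)_\fm$ is free of rank one over it. Suppose moreover that $h\in\calh$ acts on $\cala(k)_\fm$ by a generator of the socle of $R_0/\vp$, and by zero on the other localizations. Then $\Res_\psi(h)\neq0$.
\end{Prop}
\begin{proof}
Let $B$ be the quotient of $R\otimes_\calo A$ by the relations $\widetilde\beta\Psi=1$ on $T(\calo_\Sigma)$. It acts on $\mathcal M=(\cala_\psi)_\fm$, and $u_j=U_j-U_j(\Pi)$ acts as the element $U_j(\Pi)(\widetilde\beta\Psi(t_j)-1)$ of $B$. Put $B_0=B/\fm_AB=R_0/\vp$.

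A tangent vector of $B/(u_1,\dots,u_r)$ consists of a deformation class $z$ and scalars $s_{v,i}$ such that the diagonal part of $z$ at $v$ is $(-s_{v,i}\psi_v)_i$. Then $z\in\Sel_\psi=0$, and so all $s_{v,i}$ vanish. Hence $\mathcal P=k[[u_1,\dots,u_r]]$ surjects onto $B$.

We apply Brochard's theorem \cite[Thm.~1.1]{Brochard}. It states that if $A\to B$ is a local map of Noetherian local rings, the embedding dimension of $B$ is at most that of $A$, and a non-zero finite $B$-module is $A$-flat, then the module is $B$-free, $B$ is $A$-flat, and $B/\fm_AB$ is an Artinian complete intersection. So $\cala(k)_\fm$ is free over $R_0/\vp$. As $\cala(\calo)_\fm$ is $\calo$-flat, it is free over $R_0$. The rank is one, because the $(\Pi,\beta)$-eigenspace is a line. This proves the first assertion, and $\mathcal M\simeq B$.

Lift $s_i$ to $y_i\in\mathcal P$, and let $J=\ker(\mathcal P\to B_0)$. The surjection $J/J^2\to\fm_AB$ is a map between free $B_0$-modules of rank $r$, so it is bijective. Hence $J$ is generated by the regular sequence $y_1,\dots,y_r$, and $B=\mathcal P/J^2$.

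Let $\epsilon_i\in\Ext^1_{\mathcal P}(B_0,B_0)$ be the class of $\mathcal M/(s_l:l\neq i)\mathcal M$. These classes arise from the standard basis of $\Ext^1_{k[[y]]}(k,k)$ by the flat base change $k[[y]]\to\mathcal P$. So the Yoneda product $\epsilon_1\cdots\epsilon_r$ generates $\Ext^r_{\mathcal P}(B_0,B_0)\simeq B_0$.

We now compute the same $\Ext$ algebra by the Koszul complex of the commuting operators $[u_j,\cdot\,]$ on $\End_k(B_0)$. There $\epsilon_i$ is represented by $(U_j^{(i)})_j$. So $\pm\epsilon_1\cdots\epsilon_r$ is represented by $\sum_\sigma\sgn(\sigma)U^{(1)}_{\sigma(1)}\cdots U^{(r)}_{\sigma(r)}$ in
\[
\Ext^r_{\mathcal P}(B_0,B_0)=\End_k(B_0)\Big/\sum_j[u_j,\End_k(B_0)].
\]
The same description applies to all of $\cala_\psi$. It shows that $\Res_\psi(h)$ is independent of the chosen $A$-basis, and so may be computed on the $\fm$-part. The trace identifies the quotient above with the dual of the commutant of the $u_j$, which is $B_0$. Therefore $\Res_\psi$ generates $\Hom_k(B_0,k)$ over $B_0$, and it is non-zero on the socle.
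\end{proof}

By Propositions \ref{Prop:primes} and \ref{Prop:RT}, $R_0$ is always a finite flat complete intersection, and $R_0[1/p]$ is reduced at $\wp$. The annihilator of $\wp$ is a saturated $\calo$-line $\calo e_\Pi$, so $e_\Pi$ generates the socle of $R_0/\vp$. For a complete intersection, the valuation of the image of $e_\Pi$ in $\calo$ equals the length of $\wp/\wp^2$ \cite{dSRS}. Thus $\Sel(F)$ is finite, and we may scale $e_\Pi$ so that this image is $\fc$.

\begin{Thm}\label{Thm:Theta}
There is $\Theta\in\mathcal I^r\subset\calo[\calg]$ such that $\chi(\Theta)=\fc\,\call_\Sigma(\chi)/\call_\Sigma^*$ for all $\chi$. If $D_\psi$ is defined and $\Sel_\psi=0$, then $D_\psi\Theta\neq0$.
\end{Thm}
\begin{proof}
The image of $\calh$ in $\End\cala(\calo)$ is the product of its localizations. So some $h\in\calh$ acts as $e_\Pi$ at $\fm$ and as zero elsewhere. On $\cala(\cc)$ it is $\fc$ times the projector onto the $(\Pi,\beta)$-eigenline. By Proposition \ref{Prop:spec} we may take $\Theta=g^{-1}U_0(\Pi)^{-1}\mathbf I(h)$, and $U_0(\Pi)$ is a unit. By Proposition \ref{Prop:geom} and Theorem \ref{Thm:residue}, $D_\psi\mathbf I(h)=\pm\Res_\psi(h)$. This is non-zero by Proposition \ref{Prop:RT}.
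\end{proof}

\section{The proofs of Theorems \ref{Thm:main} and \ref{Thm:period}}\label{s:proof}

We return to the original field $F$. Theorem \ref{Thm:Theta}, with $Q=\emptyset$ and $\calg=\Gamma/\Gamma^{p^a}$ for all $a$, gives a compatible sequence of elements. This proves Theorem \ref{Thm:main}(1).

\subsection{One choice of primes for two fields}
Fix $m\geq1$. Apply Proposition \ref{Prop:primes} with $N$ so large that $p^N>rp^{2m+1}$. This is possible because $r$ is bounded. The characters $\ell$ and $\ell_q$ map the idele classes of $F$ to
\[
\calg=\zz/p^N\times(\zz/p^N)^Q.
\]
Composing with the norm, they map those of $F_m$ to $\calg_m=p^m\zz/p^N\zz\times(\zz/p^N)^Q$. On $\calg_m$ define
\[
\psi_m=p^{-m}\ell+\sum_qa_q\ell_q\pmod p .
\]
This is not the restriction of $\psi$. Since $\ell(F_q^\times)\subset p^{N-1}\zz_p$, the places of $Q$ split completely in $F_m$, and $\psi_m$ agrees with $\psi$ there.

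\begin{Lem}\label{Lem:descent}
The Selmer group $\Sel_{\psi_m}$ over $F_m$ vanishes.
\end{Lem}
\begin{proof}
Otherwise it contains a non-zero class fixed by the $p$-group $\Gal(F_m/F)$. As $H^0(F_m,\Ad/\vp)=0$, this is the restriction of a class $z$ over $F$. We show that $z\in\Sel_\psi$, which is a contradiction. The conditions away from $p$ are clear.

Let $v\mid p$. The image of $z$ in $H^1(F_v,\Ad/\fb)$ dies over $F_{m,v}$. It is zero, because $\Ad/\fb$ has no invariants over $F_{m,v}$. The diagonal part $d$ of $z$ restricts over $F_{m,v}$ to $x\otimes p^{-m}\ell$ for some $x\in\ft$. Choose $g\in G_{F_v}$ with $\ell(g)=1$. Then $x=d(g^{p^m})=p^md(g)=0$. So $d$ factors through $\Gal(F_{m,v}/F_v)$, and hence lies in $\ft\otimes\ell=\ft\otimes\psi_v$.
\end{proof}

\subsection{The period relation}
\begin{proof}[Proof of Theorem \ref{Thm:period}]
Let $\Theta\in\calo[\calg]$ and $\Theta_m\in\calo[\calg_m]\subset\calo[\calg]$ be the elements of Theorem \ref{Thm:Theta} for $F$ and $F_m$. For a character $\chi$ of $\calg/\calg_m=\Gal(F_m/F)$, let $\Theta^\chi$ be the twist of $\Theta$ by $\chi$. The $L$-factors and $\gamma$-factors in \eqref{eqn:L} are inductive, since the Langlands constant of a cyclic extension of odd degree is $1$. Comparing values at all characters of $\calg$ gives
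\begin{equation}\label{eqn:product}
\Theta_m=\frac{\Omega(\Pi)^{p^m}}{\Omega(\Pi_m)}\prod_\chi\Theta^\chi .
\end{equation}
Here the factors of $\call_\Sigma^*/\call_{S_p}^*$ cancel, because $Q$ splits completely in $F_m$.

By Lemma \ref{Lem:descent} and Theorem \ref{Thm:Theta}, $\Theta_m$ is non-zero modulo $\vp$. The product is integral, and it reduces to $\ov\Theta^{\,p^m}$ in
\[
k[\calg]=k[Y_0,\dots,Y_{|Q|}]/(Y_i^{p^N}).
\]
By Theorem \ref{Thm:Theta}, the lowest homogeneous part of $\ov\Theta$ has degree exactly $r$. As $rp^m<p^N$, its $p^m$-th power is non-zero. So the scalar in \eqref{eqn:product} is a unit.

For the second formulation, write $b_{ij}=\beta_{v,j}/\beta_{v,i}$, and let $d_v$ generate the different of $F_v$. For any layer, \eqref{eqn:L} gives
\[
\call_{S_p}^*=L(0,\Pi,\Ad)\prod_{v\mid p}\prod_{i<j}b_{ij}(d_v)|d_v|^{1/2}\,\big(1-b_{ij}(\vp_v)\big)\big(1-|\vp_v|b_{ij}(\vp_v)\big).
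\]
By \eqref{eqn:slopes}, $1-b_{ij}(\vp_v)$ is a unit and $|\vp_v|b_{ij}(\vp_v)$ is integral. If the latter were congruent to $1$, a ratio of two residual diagonal characters would be $\omega$. So the last two factors are units. By \eqref{eqn:slopes} again, the remaining factors have total valuation $\kappa\val(D_m)$ over $F_m$.
\end{proof}

\subsection{The Iwasawa invariants}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
Since $S_p$ is totally ramified in $F_m$, inductivity gives
\[
\call^*_{S_p}(\Pi_m)=\call^*_{S_p}(\Pi)\prod_{\chi^{p^m}=1,\ \chi\neq1}\call_{S_p}(\chi).
\]
Dividing by $\Omega(\Pi)^{p^m}$ and using Theorem \ref{Thm:period} proves (2).

For (3) we follow Iwasawa's argument for class groups. Put $\Sel_\infty=\varinjlim\Sel(F_m)$. As in Lemma \ref{Lem:descent}, $\Sel_\infty^{\Gamma^{p^m}}$ is the group of classes over $F_m$ that satisfy the conditions of $\Sel(F_m)$, except that the diagonal parts need only become unramified over $F_\infty$. Let $g_v$ generate the inertia subgroup of the abelian group $\Gal(F_{\infty,v}^{\mathrm{ur}}/F_v)$. Evaluating diagonal parts at $g_v^{p^m}$ gives a map
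\[
\mathrm{ev}_m:\Sel_\infty^{\Gamma^{p^m}}\to\bigoplus_{v\mid p}\ft\otimes\qq_p/\zz_p
\]
with kernel $\Sel(F_m)$. In particular $X_\infty$ is finitely generated.

The transfer sends $g_v$ to $g_v^{p^m}$. So $\mathrm{ev}_m=\mathrm{ev}_0\circ\nu_m$, where $\nu_m=(g^{p^m}-1)/(g-1)$ for a generator $g$ of $\Gamma$. It follows that $\Sel(F_m)=\{z\in\Sel_\infty:\nu_mz\in\Sel(F)\}$. Its dual is $X_\infty/\nu_mY$, where $Y$ is the annihilator of $\Sel(F)$, a submodule of finite index.

These quotients are finite, so $X_\infty$ is torsion. The structure theorem for $\calo[[\Gamma]]$-modules gives
\[
\len\Sel(F_m)=\mu(X_\infty)p^m+\lam(X_\infty)\val(p)\,m+O(1).
\]
By Weierstrass preparation, the right-hand side of (2) has the same expansion with $\mu(L_p)$ and $\lam(L_p)$. This proves (3).
\end{proof}

\begin{thebibliography}{BBDS}
\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
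\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).
\bibitem[Bro]{Brochard} S. Brochard, \emph{Proof of de Smit's conjecture: a freeness criterion}, Compos. Math. 153 (2017).
\bibitem[BBDS]{BBDS} D. Bullach, D. Burns, A. Daoud and S. Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, preprint.
\bibitem[BK]{BK} C. Bushnell and P. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, 1993.
\bibitem[Car]{Caraiani} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CLZ]{CLZ} R. Chen, W. Lu and W. Zhang, \emph{Faltings heights and subleading terms of adjoint $L$-functions}, preprint.
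\bibitem[CPS]{CPS} E. Cline, B. Parshall and L. Scott, \emph{Cohomology of finite groups of Lie type I}, Publ. Math. IH\'ES 45 (1975).
\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CPR]{CPR} J. Coates and B. Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\qq$}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[DK]{DK} S. Dasgupta and M. Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. 197 (2023).
\bibitem[DKS]{DKS} S. Dasgupta, M. Kakde and J. Silliman, \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field}, arXiv:2312.09849.
\bibitem[DR]{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
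\bibitem[dSRS]{dSRS} B. de Smit, K. Rubin and R. Schoof, \emph{Criteria for complete intersections}, in Modular forms and Fermat's last theorem, Springer, 1997.
\bibitem[FLO]{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem[Fli]{Flicker} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).
\bibitem[Ger]{Geraghty} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).
\bibitem[Gre]{Greenberg} R. Greenberg, \emph{Iwasawa theory for $p$-adic representations}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[Gro]{Gross} B. Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo 35 (1988).
\bibitem[Hid]{Hida} H. Hida, \emph{Adjoint Selmer groups as Iwasawa modules}, Israel J. Math. 120 (2000).
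\bibitem[Lab]{Labesse} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.
\bibitem[LXZ]{LXZ} S. Leslie, J. Xiao and W. Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists: Fundamental lemmas}, arXiv:2503.09500.
\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, arXiv:2109.05272.
\bibitem[Lip]{Lipman} J. Lipman, \emph{Residues and traces of differential forms via Hochschild homology}, Contemp. Math. 61, 1987.
\bibitem[LZ]{LZ} D. Loeffler and S. Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. Reine Angew. Math. 752 (2019).
\bibitem[Lu]{Lu} W. Lu, \emph{A relative trace formula approach to the stable trace formula on the unitary group}, preprint.
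\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).
\bibitem[MSY]{MSY} A. Mihatsch, S. Sankaran and T. Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, preprint.
\bibitem[Ram]{Ram} D. Ramakrishnan, \emph{A theorem on $\GL(n)$ \`a la Tchebotarev}, preprint, 2018.
\bibitem[Ri1]{Ric1} T. Ricoul, \emph{A divisibility of automorphic periods for the real quadratic base change of $\GL_3$}, arXiv:2609.26477.
\bibitem[Ri2]{Ric2} T. Ricoul, \emph{Stable base change from unitary groups in three variables and integral relation of automorphic periods}, arXiv:2609.26500.
\bibitem[Sha]{Shahidi} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS Colloq. Publ. 58, 2010.
\bibitem[TU]{TU} J. Tilouine and E. Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.
\bibitem[Tw]{Tw} \emph{Twisted adjoint $p$-adic $L$-function for ordinary families on unitary groups}, arXiv:2612.15957.
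\bibitem[Urb]{Urban} E. Urban, \emph{Selmer groups and the Eisenstein--Klingen ideal}, Duke Math. J. 106 (2001).
\bibitem[Wil]{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).
\bibitem[Xia]{Xiao} J. Xiao, Ph.D. thesis, Massachusetts Institute of Technology, 2019.
\bibitem[Yun]{Yun} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).
\end{thebibliography}

\end{document}
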